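\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\theoremstyle{definition}
\newtheorem*{ntn}{Notation}

\newcommand{\gap}{\vspace{1ex}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\co}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Hi}{\mathcal{H}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\La}{\mathcal{L}}
\newcommand{\eps}{\epsilon}
\newcommand{\inner}{\mathbin{\lrcorner}}
\newcommand{\norm}[1]{\left\Vert #1\right\Vert}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Str}{Str}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}
\newcommand{\ntr}{\widetilde{\tr}\,}

\begin{document}

\title[Finite-Dimensional Quantization]{Finite-Dimensional Quantization\\ of Poisson Manifolds}
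\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The closed Poisson manifolds that can be quantized by matrix algebras of
subexponential size are determined. They are the ones that are recurrent, in
a sense modeled on the chain recurrence of a flow. (Every unimodular Poisson
manifold is recurrent.) The quantizations are constructed from quantized
vector bundles over a flat torus. The classical limits of their traces are
exactly the invariant probability measures.

The correspondence principle is imposed in operator norm, to first order in
$\hbar$.
\end{abstract}

\tableofcontents

\section{Introduction}
A finite-dimensional quantization replaces the functions on a space by
matrices. As the matrices grow, their products approach the product of
functions, and their rescaled commutators approach a Poisson bracket. A field
on such a space has finitely many degrees of freedom, which is why these
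quantizations are used as regularizations. The most basic question about
them is which spaces have one.

In \cite{haw1}, Hawkins quantized the equivariant vector bundles over compact
coadjoint orbits. He justified this choice of spaces by the expectation that
finite-dimensional algebras require a nondegenerate Poisson bracket.
Prequantizable compact symplectic manifolds can indeed be quantized. However,
so can $S^2\times S^1$, by taking direct sums over its symplectic leaves. A
general Poisson manifold is much harder to treat. Its leaves may all be
noncompact, they may grow exponentially, and their dimensions may jump.

This paper gives a necessary and sufficient condition, assuming only that the
matrices grow more slowly than exponentially in $1/\hbar$. The obstruction is
an exact differential form, of mixed degree, which is positive on the
exponential of the Poisson bivector. If there is no such form, then there is
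a completely positive quantization of polynomial growth. In particular,
\emph{every closed Poisson manifold with an invariant volume can be quantized
by matrices}.
\gap

The construction uses quantized vector bundles. A Poisson map from a
symplectic torus onto the manifold would give a quantization by composition,
but such a map rarely exists. I show that there is a \emph{many-valued} map
which is as nearly Poisson as we like. Its values are the joint eigenvalues
of commuting endomorphisms of a vector bundle over the torus. Quantizing that
bundle quantizes the manifold.
\gap

I begin in Section \ref{quant} with the definition of quantization. Section
\ref{classical} describes the classical condition, recurrence, and ends with
the statement of the two theorems. The condition is shown to be necessary in
Section \ref{obstruction}.

The quantization of a vector bundle over the torus is reviewed in Section
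\ref{torus}. The main construction is in Section \ref{main}. I first find the
multiplicities of the sheets of the many-valued map, and then assemble them
into a bundle.

The criterion is worked out for spheres, and for some foliations, in Section
\ref{examples}. Earlier work, and what is left open, are discussed in Section
\ref{final}. Appendix \ref{smoothing} contains a duality argument, and
Appendix \ref{bundles} the topological step in the construction. The
principal symbols are listed at the end.

\section{Quantization}
\label{quant}
\begin{ntn}
$M$ is a closed manifold of dimension $d\geq1$. Fix an embedding
$M\subset\R^l$ with $l$ even, and use the induced metric. The nearest point
retraction from a tubular neighborhood onto $M$ is $\varrho$.

Let $\pi$ be a smooth, real bivector field on $M$, and write
$\{f,g\}=\langle df\wedge dg,\pi\rangle$ and $\pi_j=\pi^{\wedge j}/j!$. The
Jacobi identity is assumed only when $\pi$ is called \emph{Poisson}. The
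trace normalized by $\ntr1=1$ is $\ntr$.
\end{ntn}

By a \emph{quantization} of $(M,\pi)$ I mean positive numbers $\hbar_N\to0$,
nonzero finite-dimensional Hilbert spaces $\Hi_N$, and unital,
$*$-preserving linear maps
$$
P_N:C^\infty(M)\to\A_N:=\End\Hi_N
$$
such that, for all $f$ and $g$,
\begin{gather}
\norm{P_N(f)}\to\norm f_\infty\;,\label{Q1}\\
\norm{P_N(f)P_N(g)-P_N(fg)}\to0\;,\label{Q2}\\
\norm{(i\hbar_N)^{-1}[P_N(f),P_N(g)]-P_N(\{f,g\})}\to0\;.\label{Q3}
\end{gather}
The first two conditions give a general quantization in the sense of
\cite{haw1}, and the third identifies its bracket. Call the quantization
\emph{subexponential} if $\hbar_N\log\dim\Hi_N\to0$. A probability measure
$\mu$ is its \emph{limit trace} if $\ntr P_N(f)\to\int f\,d\mu$ for all $f$.

\subsection{The first order term}
\label{firstorder}
The quantizations constructed here have a prescribed product to first order.
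Write
\begin{equation}
\pi=\sum_{j=1}^mA_j\wedge A_{m+j}
\label{decomp}
\end{equation}
with real vector fields $A_1,\dots,A_{2m}$. This is always possible, because
the gradients of the coordinates of $\R^l$ span $TM$. Define
\begin{equation}
G(df,dg):=\sum_{a=1}^{2m}(A_af)(A_ag)\;,\qquad
\Gamma(f,g):=\tfrac12G(df,dg)-\tfrac i2\{f,g\}\;.
\label{Gamma}
\end{equation}
Any contravariant metric $G$ for which $G-i\pi$ is positive definite arises
in this way. To see this, embed $T^*M\otimes\co$, with that Hermitian form,
isometrically in a trivial bundle $M\times\co^m$, and write the components of
the embedding as $A_j-iA_{m+j}$.

\section{Classical Poisson Manifolds}
\label{classical}
\subsection{Invariant measures}
\label{invariant}
A $k$-vector field $\kappa$ and a measure $\mu$ define a current
$\kappa\mu:\alpha\mapsto\int\langle\alpha,\kappa\rangle\,d\mu$. It is a
\emph{cycle} if it vanishes on exact forms. The measure is \emph{invariant}
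if $\pi\mu$ is a cycle, that is, if $\int\{f,g\}\,d\mu=0$ for all $f$ and
$g$. A Poisson manifold is \emph{unimodular} if it has a smooth, positive,
invariant density.

Suppose that $\mu$ is the limit trace of a quantization. The trace of a
totally antisymmetrized product of $2j$ matrices is zero, because a cyclic
permutation of $2j$ objects is odd. Apply this to $P_N(f_1),\dots,
P_N(f_{2j})$, group the factors into $j$ commutators, and divide by
$(i\hbar_N)^j$. In the limit,
$$
\int\langle df_1\wedge\dots\wedge df_{2j},\pi_j\rangle\,d\mu=0\;.
$$
Every exact $2j$-form is a sum of such products, so every $\pi_j\mu$ is a
cycle. For $j=1$ this says that $\mu$ is invariant, and hence that
$\int\{f_0,f_1\}g\,d\mu=\int f_0\{f_1,g\}\,d\mu$. The case $j=2$ then reads
$$
\int f_0\bigl(\{f_1,\{f_2,f_3\}\}+\{f_2,\{f_3,f_1\}\}
+\{f_3,\{f_1,f_2\}\}\bigr)\,d\mu=0\;.
$$
So \emph{a limit trace is invariant, and the Jacobi identity holds on its
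support}.

Conversely, suppose that $\pi$ is Poisson and $\mu$ is invariant. Let $\iota$
be contraction with $\pi$. The Jacobi identity says that
$[\iota,[\iota,d]]=0$ (see \cite{kos}), so
$\iota^jd=d\iota^j+j[\iota,d]\iota^{j-1}$. For a $(2j-1)$-form $\beta$ this
gives $\iota^jd\beta=j\,\iota\,d(\iota^{j-1}\beta)$, which has integral zero.
Again, \emph{every $\pi_j\mu$ is a cycle}.

\subsection{Recurrence}
\label{recurrence}
For $\delta>0$, a \emph{$\delta$-cycle} consists of a smooth, positive
probability density $\mu$ and smooth $2j$-vector fields $\kappa_j$, for
$1\leq j\leq d/2$, such that each $\kappa_j\mu$ is a cycle and
$$
|\kappa_j-\pi_j|<\delta\quad\text{everywhere}.
$$
Call $\pi$ \emph{recurrent} if it has a $\delta$-cycle for every $\delta>0$.
The densities are allowed to degenerate as $\delta\to0$.

A \emph{Lyapunov form} is a collection of real, exact $2j$-forms $\alpha_j$,
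for $1\leq j\leq d/2$, not all zero, such that for some $\delta>0$
\begin{equation}
\sum_j\langle\alpha_j,\pi_j\rangle\geq\delta\sum_j|\alpha_j|
\quad\text{everywhere}.
\label{lyap}
\end{equation}
It plays the part of the differential of a Lyapunov function for a flow. It
is shown in Appendix \ref{smoothing} that $\pi$ is recurrent if it has no
Lyapunov form.

If $\pi$ is Poisson and $\mu$ is invariant, then the left side of
\eqref{lyap} has integral zero. Hence an invariant measure of full support
excludes Lyapunov forms.

\subsection{The criterion}
\begin{thm}
\label{thm1}
The following are equivalent.
\begin{enumerate}
\item[(a)] $(M,\pi)$ has a subexponential quantization.
\item[(b)] $\pi$ has no Lyapunov form.
\item[(c)] $\pi$ is recurrent.
\end{enumerate}
If these hold, then for every decomposition \eqref{decomp} there is a
quantization with $\hbar_N=1/N$ and $\dim\Hi_N\leq N^{m+1}$, whose maps $P_N$
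are completely positive and surjective, and which satisfies
\begin{equation}
\norm{P_N(f)P_N(g)-P_N\bigl(fg-\tfrac1N\Gamma(f,g)\bigr)}
\leq\frac{\eps_N}N\norm f_{C^2}\norm g_{C^2}
\label{expansion}
\end{equation}
for a sequence $\eps_N\to0$.
\end{thm}

\begin{thm}
\label{thm2}
If $\pi$ is Poisson and recurrent, then the limit traces of its quantizations
are exactly the invariant probability measures. Each of these is the limit
trace of a quantization of the kind described in Theorem \ref{thm1}.

For arbitrary $\pi$, a probability measure $\mu$ of full support is the limit
trace of a quantization if and only if $\pi$ is Poisson and $\mu$ is
invariant. No growth condition is needed for this.
\end{thm}

\section{The Obstruction}
\label{obstruction}
Suppose that there is a subexponential quantization, and also a Lyapunov form
$\alpha_j=d\beta_j$ satisfying \eqref{lyap}. I will derive a contradiction by
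constructing exact cycles from the matrices.

\begin{ntn}
The index $N$ is suppressed, and $o(1)$ refers to $N\to\infty$. The
coordinates of $\R^l$ are $x_a$, and
$$
\pi_{ab}:=\{x_a,x_b\}\;,\qquad X_a:=P(x_a)\;,\qquad
B_{ab}:=(i\hbar)^{-1}[X_a,X_b]\;.
$$
Let $r>0$ be a small radius, to be fixed later. Constants $C$ do not depend
on $r$ or $N$.
\end{ntn}

\subsection{Localization}
For real $f$, applying \eqref{Q1} to a large constant minus $f$ shows that
the least eigenvalue of $P(f)$ tends to $\min f$. This, and
\eqref{Q1}--\eqref{Q3}, hold uniformly on bounded subsets of any
finite-dimensional space of functions.

Since the quantization is subexponential, we can choose $t=t_N\to\infty$ such
that $t\hbar\to0$ and $\log\dim\Hi=o(t)$. For $y\in\R^l$ define
$$
K_y:=\sum_a(X_a-y_a)^2\;,\qquad Z(y):=\tr e^{-tK_y}\;.
$$
Then $K_y=P(|x-y|^2)+o(1)$. Comparing $Z$ with its largest term gives
\begin{equation}
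t^{-1}\log Z(y)\to-\dist(y,M)^2
\label{Zlimit}
\end{equation}
uniformly on compact sets.

Now let $\dist(y,M)\leq r$, and put $B'_{ab}:=B_{ab}-\pi_{ab}(\varrho y)$. On
$M$ we have $|\pi_{ab}(x)-\pi_{ab}(\varrho y)|^2\leq C(|x-y|^2+r^2)$.
Therefore, for large $N$,
$$
(B'_{ab})^2\leq C(K_y+r^2)\;.
$$
So $B'_{ab}$ has norm at most $Cr$ on the spectral subspace
$K_y\leq4r^2$. By \eqref{Zlimit}, the complementary subspace contributes at
most $e^{-tr^2}Z(y)$ to $Z(y)$. In the Schatten norm of exponent $1/s$, for
$0<s\leq1$, this gives
\begin{equation}
\norm{B'_{ab}\,e^{-stK_y}}_{1/s}\leq C\bigl(r+e^{-str^2}\bigr)Z(y)^s\;.
\label{schatten}
\end{equation}

\subsection{The Chern character}
Let $\gamma_1,\dots,\gamma_l$ be self-adjoint Clifford generators on the
graded spinor space. The supertrace vanishes on products of fewer than $l$ of
them, and $\Str(\gamma_1\cdots\gamma_l)\neq0$. Consider the superconnection
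$$
\mathbb A:=d+\sqrt t\sum_a\gamma_a\otimes(X_a-y_a)
$$
over $\R^l$. Its square is $tK_y-V$, where
$$
V=\sqrt t\sum_ady_a\,\gamma_a-it\hbar\sum_{a<b}\gamma_a\gamma_bB_{ab}\;.
$$
The form $\Omega:=\Str e^{-\mathbb A^2}$ is closed \cite{qui}. Expand it by
Duhamel's formula,
$$
\Omega=\sum_{k\geq0}\int_{s_0+\dots+s_k=1}
\Str\bigl(e^{-s_0tK_y}Ve^{-s_1tK_y}\cdots Ve^{-s_ktK_y}\bigr)\,ds\;.
$$
Each term is a Clifford supertrace times a trace over $\Hi$. By H\"older's
inequality, the latter is at most $Z(y)$ times the product of the norms of
the $B$'s that occur.

Consider the part $\Omega_{l-2j}$ of degree $l-2j$. Its terms have $l-2j$
factors $\sqrt t\,dy_a\gamma_a$. To have a nonzero supertrace, a term must
also have at least $j$ factors $B$. The terms with more than $j$ add up to
$O(t\hbar)\,t^{l/2}\hbar^jZ$.

In the terms with exactly $j$, replace each $B_{ab}$ by the number
$\pi_{ab}(\varrho y)$. Every error term contains some $B'_{ab}$ followed by
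some $e^{-stK_y}$. By \eqref{schatten} and integration over the simplex, the
total error is at most $(Cr+o(1))\,t^{l/2}\hbar^jZ$.

After this replacement the exponentials combine to give $Z$. There are
exactly $l$ Clifford generators in each product, so under the supertrace they
behave as generators of an exterior algebra. What remains is
$$
c_j\,t^{l/2}\hbar^jZ\;\pi_j(\varrho y)\inner dy\;,
$$
where $dy=dy_1\wedge\dots\wedge dy_l$, and $c_j\neq0$ depends only on $j$ and
$l$.

Define (possibly complex) multivector fields $\kappa_j$ on $\R^l$ by
$\Omega_{l-2j}=c_jt^{l/2}\hbar^jZ\,\kappa_j\inner dy$. We have shown that
\emph{each $\kappa_jZ\,dy$ is a cycle, and}
\begin{equation}
|\kappa_j(y)-\pi_j(\varrho y)|\leq Cr+o(1)
\quad\text{\emph{uniformly for} }\dist(y,M)\leq r\;.
\label{kappa}
\end{equation}

\subsection{The contradiction}
Let $0\leq\chi\leq1$ be smooth, supported where $\dist(y,M)<r$, and equal to
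$1$ where $\dist(y,M)\leq r/2$. Testing the cycles on
$d(\chi\varrho^*\beta_j)$ gives
\begin{equation}
\int\chi\sum_j\langle\varrho^*\alpha_j,\kappa_j\rangle Z\,dy
=-\int\sum_j\langle d\chi\wedge\varrho^*\beta_j,\kappa_j\rangle Z\,dy\;.
\label{test}
\end{equation}
The derivative of $\varrho$ at $y$ is bounded, and it is $1+O(r)$ on
$T_{\varrho y}M$. So if $r$ is fixed small enough and $N$ is large,
\eqref{lyap} and \eqref{kappa} give
$$
\operatorname{Re}\sum_j\langle\varrho^*\alpha_j,\kappa_j\rangle
\geq\tfrac\delta2\sum_j|\alpha_j(\varrho y)|\;.
$$
The right side of this is positive on some open set where $\dist(y,M)<r/4$.
By \eqref{Zlimit}, the real part of the left side of \eqref{test} is at least
$e^{-tr^2/16-o(t)}$. The right side of \eqref{test} has absolute value at
most $e^{-tr^2/4+o(t)}$. This is impossible, so (a) implies (b) in Theorem
\ref{thm1}.

\section{Quantized Vector Bundles over the Torus}
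\label{torus}
\begin{ntn}
$W=\R^n$, where $n=2m$. Its points are written $b$, and its basis vectors
$w_a$. The standard bivector is $J=\sum_jw_j\wedge w_{m+j}$, and
$U=\mathrm U(m)$ is the group of orthogonal maps that preserve $J$.

$\T$ is the quotient of $W$ by a cubic lattice. The spacing is chosen so that
$\T$ carries a Hermitian line bundle $L$ with connection, for which
$[\nabla_j,\nabla_{m+j}]=i$ and the other covariant derivatives commute.
\end{ntn}

Let $E$ be any nonzero Hermitian vector bundle over $\T$ with a unitary
connection. The formula derived in this section is known in greater
generality \cite{ioo,m-m}. The flat case has a short proof, so I include it.
Error terms are in operator norm, with constants depending on $E$ and its
connection.

On sections of $L^N\otimes E\otimes\Lambda^*\co^m$ define
$$
a_j:=\tfrac1{\sqrt2}(\nabla_j-i\nabla_{m+j})\;,\qquad
D:=\sum_j(e_ja_j+e_j^*a_j^*)\;,
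$$
where $e_j$ is exterior multiplication by the $j$th basis vector. Up to
bounded terms, $[a_j,a_k^*]=N\delta_{jk}$ and $[a_j,a_k]=0$. Hence, with
$\mathbf n=\sum e_je_j^*$,
\begin{equation}
D^2=\sum_ja_j^*a_j+N\mathbf n+O(1)\;.
\label{weitz}
\end{equation}
In odd degree, $D^2\geq N':=N-C$. For large $N$ the kernel of $D$ is
therefore even, and by the index theorem its dimension is $O(N^m)$ and
nonzero. Let $\Pi$ be the projection onto the kernel. Equation \eqref{weitz}
gives
\begin{equation}
a_j\Pi=O(1)\;,\qquad \mathbf n\Pi=O(N^{-1/2})\;,\qquad
e_j^*\Pi=O(N^{-1/2})\;.
\label{ground}
\end{equation}

For a section $F$ of $\End E$, let $T_N(F):=\Pi F\Pi$, acting on $\ker D$.
The map $T_N$ is unital and completely positive. For smooth $F$ write
$\partial_jF:=[a_j,F]$ and $\bar\partial_jF:=-[a_j^*,F]$, and put
$S_F:=\sum_je_j(\partial_jF)\Pi$. By \eqref{ground},
$$
DF\Pi=S_F+O(N^{-1/2})\;,\quad a_kS_F=O(1)\;,\quad
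(\mathbf n-1)S_F=O(N^{-1/2})\;.
$$
The range of $S_F$ is odd, and there $0\leq\mathbf n-1\leq(\mathbf n-1)^2$.
So \eqref{weitz} gives $S_F^*(D^2-N')S_F=O(1)$. In odd degree we also have
$$
0\leq N'^{-1}-D^{-2}\leq N'^{-2}(D^2-N')\;.
$$
Using the Cauchy--Schwarz inequality for the positive operator in the middle,
\begin{align*}
T_N(FF')-T_N(F)T_N(F')&=(DF^*\Pi)^*D^{-2}(DF'\Pi)\\
&=N^{-1}S_{F^*}^*S_{F'}+O(N^{-3/2})\;.
\end{align*}
Finally, $e_j^*e_k=\delta_{jk}-e_ke_j^*$, and the second term is negligible
by \eqref{ground}. Only two derivatives of $F$ and $F'$ have been used, so
\begin{multline}
T_N(F)T_N(F')=T_N\Bigl(FF'-\tfrac1N\sum_j\bar\partial_jF\,\partial_jF'\Bigr)\\
+O\bigl(N^{-3/2}\norm F_{C^2}\norm{F'}_{C^2}\bigr)\;.
\label{toeplitz}
\end{multline}

Any weak cluster point of the states $\ntr T_N$ is tracial, so it has the
form $F\mapsto\int\ntr F\,d\varsigma$. Equation \eqref{toeplitz} for scalar
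functions shows that $\varsigma$ annihilates Poisson brackets on $\T$. Every
nontrivial character of $\T$ is a multiple of a bracket of two characters, so
$\varsigma$ is the normalized Haar measure $db$. Applying this to the powers
of $F^*F$ also gives a lower bound for the norm. Thus
\begin{equation}
\ntr T_N(F)\to\int_\T\ntr F\,db\;,\qquad\norm{T_N(F)}\to\norm F\;.
\label{tlimits}
\end{equation}

\section{Quantization of Recurrent Manifolds}
\label{main}
Assume that $\pi$ is recurrent, and fix a decomposition \eqref{decomp}.

\begin{ntn}
Three small parameters will be chosen, in this order: an accuracy $\eps$, a
number $\delta$ together with a $\delta$-cycle $(\mu,\kappa)$, and a mesh
size $\eta\leq\eps$. Constants $C$, and those implied by $O(\,\cdot\,)$,
depend on none of these. Constants $C_\eps$ depend on $\eps$, and
$C_{\eps,\mu}$ also on the $\delta$-cycle.
\end{ntn}

\subsection{Frames}
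\label{frames}
Let $A(x):W\to T_xM$ take $w_a$ to $A_a(x)$. It maps $J$ to $\pi(x)$. So does
$$
A(z):=A(x)\circ u\;,\qquad z=(x,u)\in\F:=M\times U\;.
$$
The $A(z)$ will be the approximate slopes of the sheets of the many-valued
map. Give $\F$ the measure $\nu=\mu\times du$, where $du$ is the normalized
Haar measure.

The $U$-invariant elements of $\Lambda^*W$ are spanned by the powers of $J$.
Hence, for $\xi\in\Lambda^kW$,
$$
\int_UA(x,u)\xi\,du=\varepsilon(\xi)\,\pi_j(x)\;,
$$
where $\varepsilon$ is a linear functional, $k=2j$, and the right side is
read as zero for odd $k$. This is how the cycles $\kappa_j\mu$ enter. We set
$\kappa_0=\pi_0=1$, and $\kappa_j=0$ for $j>d/2$.

Let $\{R_i\}$ be an orthonormal basis of left invariant vector fields on $U$,
for a bi-invariant metric. Since $U$ is connected, we can solve
$$
\sum_iR_i^2\,g=A(x,u)\xi-\varepsilon(\xi)\pi_j(x)
$$
for a smooth $g(x,u)\in\Lambda^kT_xM$ with mean zero over $U$. It depends
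linearly on $\xi$. For a $k$-form $\gamma$ on $\F$, define
$c(\gamma)\in\Lambda^kW^*$ by
$$
c(\gamma)(\xi):=\varepsilon(\xi)\int\langle\gamma,\kappa_j\rangle\,d\nu
-\sum_i\int\langle R_i\inner d\gamma,R_ig\rangle\,d\nu\;.
$$
Both terms vanish when $\gamma$ is exact. In the second term, use Cartan's
formula, and integrate by parts over $U$ and over $M$. The result is
\begin{equation}
c(\gamma)(\xi)=\int\Bigl[\langle\gamma,A(z)\xi\rangle
+\varepsilon(\xi)\langle\gamma,\kappa_j-\pi_j\rangle
+\sum_i\langle R_i\inner\gamma,g_i\rangle\Bigr]d\nu\;,
\label{cformula}
\end{equation}
where the $g_i$ are smooth $(k-1)$-vector fields depending on $\xi$ and
$\mu$. For a function, $c(\gamma)=\int\gamma\,d\nu$.

A form on $W\times\F$ can be written as $\sum_Idb_I\wedge\gamma_I(b)$, where
the $\gamma_I(b)$ are forms on $\F$. Define a form on $W$ by
$$
\I\Bigl(\sum_Idb_I\wedge\gamma_I(b)\Bigr):=\sum_Idb_I\wedge c(\gamma_I(b))\;.
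$$
Because $c$ vanishes on exact forms, $\I$ commutes with $d$. It is local in
$b$ and invariant under translations.

We need one estimate for $\I$. Let
$\omega=f\,\theta_1\wedge\dots\wedge\theta_k$, with $k\geq1$ and $|f|\leq1$.
Suppose that the 1-forms $\theta_a$ satisfy
\begin{equation}
|\theta_a|\leq C_\eps/\eta\;,\qquad|\theta_a(R_i)|\leq C_\eps\;,\qquad
|\theta_a(w+A(z)w)|\leq C_\eps|w|
\label{slow}
\end{equation}
for all $w\in W$. The first term of \eqref{cformula} contributes to
$\I\omega$ the average of the pullbacks of $\omega$ by $w\mapsto w+A(z)w$;
here the integrand is at most $C_\eps$. The integrand from the second term is
at most $C_\eps\delta\eta^{-k}$. In the third, one of the $\theta_a$ is
evaluated on some $R_i$, so the integrand is at most
$C_{\eps,\mu}\eta^{1-k}$. Altogether,
\begin{equation}
|\I\omega(b)|\leq\eta^{-k}\,(C_\eps\delta+C_{\eps,\mu}\eta)\;
\nu\{z\mid\omega(b,z)\neq0\}\;.
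\label{Iestimate}
\end{equation}

\subsection{Labels}
\label{labels}
Fix a linear triangulation of $W$ which is periodic under the lattice, and
shrink it by a factor $\eta$, the reciprocal of a large integer. This
triangulates $\T$. I identify a simplex with its set of vertices, call the
$n$-simplices \emph{top} simplices, and write $b_\sigma$ for the barycenter
of $\sigma$. Two points are \emph{near} if they are within $C_0\eta$, where
this bounds the diameter of the union of any two top simplices that meet.
Differences of near points are taken in $W$.

A sheet will be described at each vertex by an approximate position and
frame. Give $\R^l\times U$ the metric
$$
\dist\bigl((x,u),(x',u')\bigr)=\max\bigl(|x-x'|/\eta,\ \norm{u-u'}\bigr)\;.
$$
Take a smooth partition of unity on $\R^l$, made of lattice translates of one
function supported in the ball of radius $\eps$. Shrink it by the factor
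$\eta$, and multiply by a finite partition of unity on $U$ subordinate to
balls of radius $\eps$. This gives a partition of unity $\{\phi_\lambda\}$ on
$\R^l\times U$, with $\phi_\lambda$ supported within distance $\eps$ of a
center $\lambda$. These centers are the \emph{labels}. Only those whose first
component is within $C\eta$ of $M$ will occur; they form a finite set $\La$.

There is also a coarser partition of unity $\{\psi_\lambda\}$. At each point,
give equal weight to all labels within distance $2\eps$, and weight zero to
the others. The nonzero values of $\psi_\lambda$ are at least $1/C_\eps$.

A sheet passing through $x$ at $b$, with slope $A(z)$, would ideally have the
label
$$
\Lambda_v(b,z):=\bigl(x+A(z)(v-b),\,u\bigr)
$$
at a near vertex $v$. Call a labeling $\lambda=(\lambda_v)\in\La^\sigma$ of a
simplex \emph{admissible} if there are $z\in\F$, and $b$ near every vertex of
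$\sigma$, such that
\begin{equation}
\dist\bigl(\lambda_v,\Lambda_v(b,z)\bigr)\leq2\eps\quad\forall v\in\sigma\;.
\label{admissible}
\end{equation}

A \emph{consistent family} consists of a function $p_\sigma:\La^\sigma\to\R$
for each simplex, such that whenever $\tau\subset\sigma$, summing $p_\sigma$
over the labels of $\sigma\setminus\tau$ gives $p_\tau$. The goal is a
consistent family of probability distributions supported on admissible
labelings. These will be the relative multiplicities of the sheets. The
family is not required to come from a distribution on labelings of the whole
torus.

\subsection{Signed weights}
\label{signed}
Given a simplex $\sigma$ and a labeling $\lambda$, put
$f_v:=\phi_{\lambda_v}\circ\Lambda_v$. These are functions of $(b,z)$. For an
ordered subset $I=(i_1,\dots,i_k)$ of $\sigma$, let
$$
\omega_I:=\Bigl(\prod_{v\in\sigma\setminus I}f_v\Bigr)\,
df_{i_1}\wedge\dots\wedge df_{i_k}\;.
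$$
Choose a vertex $v\in\sigma$, and define
\begin{equation}
q_\sigma(\lambda):=\sum_{I\subset\sigma\setminus\{v\}}\int_{[v,I]}\I\omega_I\;.
\label{qdef}
\end{equation}
Here $[v,I]$ is the oriented simplex with the listed vertices. Each subset
occurs once, and its ordering does not matter.

This does not depend on the choice of $v$. Let $v'$ be another vertex, and
let $I$ avoid both. We have $d\omega_I=\sum_{i\notin I}\omega_{(i,I)}$, so
Stokes's theorem on $[v,v',I]$ gives
$$
\sum_{i\in\sigma\setminus I}\int_{[v,v',I]}\I\omega_{(i,I)}
=\int_{[v',I]}\I\omega_I-\int_{[v,I]}\I\omega_I
+\sum_{i\in I}\int_{[v,v',I\setminus i]}\I\omega_{(i,I\setminus i)}\;.
$$
Sum this over $I$. The terms on the left with $i\neq v,v'$ cancel the last
sum on the right. What remains is
$$
\sum_I\Bigl(\int_{[v,I]}\I\omega_I+\int_{[v,v',I]}\I\omega_{(v',I)}\Bigr)
=\sum_I\Bigl(\int_{[v',I]}\I\omega_I+\int_{[v',v,I]}\I\omega_{(v,I)}\Bigr)\;,
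$$
and these are the two versions of \eqref{qdef}.

Summing over the label of a vertex $i$ replaces $f_i$ by $1$. Choosing
$v\neq i$ in \eqref{qdef}, we see that this turns $q_\sigma$ into
$q_{\sigma\setminus i}$. So \emph{$q$ is a consistent family}. It has total
weight $1$ and is supported on admissible labelings, but it need not be
positive.
\gap

It is nearly positive, in the following sense. Define the nonnegative weights
\begin{align*}
m^b_\sigma(\lambda)&:=\int\prod_{v\in\sigma}\phi_{\lambda_v}(\Lambda_v(b,z))\,d\nu(z)\;,\\
m^+_\sigma(\lambda)&:=\int\prod_{v\in\sigma}\psi_{\lambda_v}(\Lambda_v(b_\sigma,z))\,d\nu(z)\;.
\end{align*}
The term $I=\emptyset$ of \eqref{qdef} is $m^v_\sigma(\lambda)$.

The forms $df_v$ satisfy \eqref{slow}. Indeed, the derivatives of
$\phi_\lambda$ are at most $C_\eps/\eta$ in $x$ and $C_\eps$ in $u$, while
the derivatives of $x+A(z)(v-b)$ along $R_i$ and along $w+A(z)w$ are
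$O(\eta)$.

Next, let $b$ be near every vertex of $\sigma$. Let $z\mapsto z'$ be the time
one flow of the vector field $A(z)(b_\sigma-b)$ on $\F$. For small $\eta$ it
changes $\nu$ by a factor between $\frac12$ and $2$. The first components of
$\Lambda_v(b_\sigma,z')$ and $\Lambda_v(b,z)$ differ by $O(\eta^2)$, so the
distance between these points is $O(\eta)$, which we may take to be at most
$\eps$. Therefore
$$
\nu\{z\mid\dist(\lambda_v,\Lambda_v(b,z))\leq\eps\ \ \forall v\in\sigma\}
\leq C_\eps\,m^+_\sigma(\lambda)\;.
$$
The set on the left contains every $z$ for which $\omega_I(b,z)\neq0$.

Now \eqref{Iestimate} bounds each term of \eqref{qdef} with $I\neq\emptyset$,
because a $k$-simplex has volume $O(\eta^k)$. It also bounds
$$
m^b_\sigma(\lambda)-m^v_\sigma(\lambda)
=\sum_{i\in\sigma}\int_{[v,b]}\I\omega_{(i)}\;.
$$
This proves that, for every $b$ near all the vertices of $\sigma$,
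\begin{equation}
|q_\sigma-m^b_\sigma|\leq\vartheta\,m^+_\sigma\;,\qquad
\vartheta:=C_\eps\delta+C_{\eps,\mu}\eta\;.
\label{nearly}
\end{equation}

\subsection{Positive weights}
\label{positive}
The errors in \eqref{nearly} are small compared with $m^+_\sigma$, but not
compared with $m^b_\sigma$. We therefore move some weight from the latter to
the former, in a way that preserves consistency exactly.

Let $\rho$ be a top simplex. If $\sigma$ does not meet $\rho$, put
$h^\rho_\sigma:=0$. Otherwise, put
$$
h^\rho_\sigma(\lambda):=\int\prod_{v\in\sigma\cap\rho}\psi_{\lambda_v}(\Lambda_v(b_\rho,z))
\prod_{v\in\sigma\setminus\rho}\phi_{\lambda_v}(\Lambda_v(b_\rho,z))\,d\nu(z)
-m^{b_\rho}_\sigma(\lambda)\;.
$$
Both $\phi$ and $\psi$ are partitions of unity, and the two terms cancel on
any face that misses $\rho$. So $h^\rho$ is a consistent family of total
weight $0$. It is supported on admissible labelings.

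Let $n_0$ be an upper bound, independent of $\eta$, for the number of top
simplices meeting a given one (itself included). Define
$$
p:=q+\frac1{n_0}\sum_\rho h^\rho\;.
$$
Let $\sigma$ be a top simplex. Then
$h^\sigma_\sigma=m^+_\sigma-m^{b_\sigma}_\sigma$, and
$h^\rho_\sigma\geq-m^{b_\rho}_\sigma$ for each $\rho$ meeting $\sigma$. By
\eqref{nearly}, both $q_\sigma$ and $q_\sigma-m^{b_\rho}_\sigma$ are at least
$-\vartheta m^+_\sigma$. Hence
\begin{equation}
p_\sigma\geq\bigl(n_0^{-1}-\vartheta\bigr)\,m^+_\sigma\;.
\label{pos}
\end{equation}
Choose $\delta$, then the $\delta$-cycle, and then $\eta$, so that
$\vartheta<n_0^{-1}$. Every simplex is a face of a top simplex, so
\emph{$p$ is a consistent family of probability distributions on admissible
labelings}.

Write $x_\lambda$ for the first component of a label. At a vertex $v$, each
of the finitely many terms defining $p_v$ moves a point of $M$ by $O(\eta)$.
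Thus
\begin{equation}
\sum_\lambda p_v(\lambda)f(\varrho x_\lambda)=\int f\,d\mu+O(\eta)\norm f_{C^1}\;.
\label{marginal}
\end{equation}
Since $\mu$ has full support, \eqref{pos} also shows that every point of $M$
is within $O(\eta)$ of some $x_\lambda$ with $p_v(\lambda)>0$.

The consistent families of probability distributions with the same support as
$p$ form a nonempty open subset of an affine space defined over $\mathbb Q$.
We can therefore take $p$ to be rational, without losing any of these
properties.

\subsection{The many-valued map}
\label{map}
Let $t_v$ be the barycentric coordinate of the vertex $v$, and put
$$
S_v:=\bigl\{t_v>\tfrac1{2n+2}\bigr\}\;,\qquad S_\sigma:=\bigcap_{v\in\sigma}S_v\;.
$$
The $S_v$ cover $\T$. It is shown in Appendix \ref{bundles} that $p$ is
realized by a Hermitian bundle $E$ over $\T$ with a unitary connection. This
means that over each $S_v$ there are mutually orthogonal, \emph{parallel}
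projections $Q_{v,\lambda}$, for $\lambda\in\La$, with sum $1$. Over
$S_\sigma$, those belonging to the vertices of $\sigma$ commute, and
\begin{equation}
Q_{\sigma,\lambda}:=\prod_{v\in\sigma}Q_{v,\lambda_v}
\quad\text{satisfies}\quad\ntr Q_{\sigma,\lambda}=p_\sigma(\lambda)\;.
\label{realize}
\end{equation}
We have no control over the rank or the curvature of $E$, and we will not
need any.

Choose a smooth partition of unity $\chi_v$, subordinate to the $S_v$, with
$|d\chi_v|\leq C/\eta$. It can be obtained by rescaling a fixed one. Near a
given point of $\T$, let $\sigma$ be the simplex of those $v$ for which the
point lies in the support of $\chi_v$. For a labeling
$\lambda_v=(x_v,u_v)$ with $p_\sigma(\lambda)>0$, define the \emph{sheet}
$$
s_\lambda(b):=\varrho\Bigl(\sum_{v\in\sigma}\chi_v(b)
\bigl[x_v+A(\varrho x_v,u_v)(b-v)\bigr]\Bigr)\;,
$$
and put
\begin{equation}
\Phi(f):=\sum_\lambda(f\circ s_\lambda)\,Q_{\sigma,\lambda}\;.
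\label{Phi}
\end{equation}
Where $\chi_v=0$, the sheet does not depend on $\lambda_v$, and the sum over
$\lambda_v$ removes the factor $Q_{v,\lambda_v}$. So these local formulas
agree. They define a unital $*$-homomorphism $\Phi$ from $C(M)$ to the
continuous sections of $\End E$. It preserves smoothness, and is bounded for
the $C^2$ norms.

Let $b'$ and $z=(x,u)$ be the points that make $\lambda$ admissible. By
\eqref{admissible},
\begin{gather*}
A(\varrho x_v,u_v)=A(z)+O(\eps)\;,\\
x_v+A(\varrho x_v,u_v)(b-v)=x+A(z)(b-b')+O(\eps\eta)\;.
\end{gather*}
The main term in the second line is the same for every $v$. Since
$\sum d\chi_v=0$ and $|d\chi_v|\leq C/\eta$, this gives
\begin{equation}
s_\lambda=x+O(\eta)\;,\qquad ds_\lambda=A(x)u+O(\eps)\;.
\label{slope}
\end{equation}

The projections are parallel, so differentiating \eqref{Phi} only
differentiates the functions $f\circ s_\lambda$. For scalar functions on $W$,
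$$
\sum_j\bar\partial_jF\,\partial_jF'=\tfrac12\langle dF,dF'\rangle
-\tfrac i2\langle dF\wedge dF',J\rangle\;,
$$
where the first pairing is the bilinear Euclidean one. This expression is
$U$-invariant, and on $df\circ A(x)$ and $dg\circ A(x)$ it takes the value
$\Gamma(f,g)(x)$. From \eqref{slope}, \eqref{marginal}, and the remark
following \eqref{marginal}, we obtain
\begin{gather}
\Bigl\Vert\sum_j\bar\partial_j\Phi(f)\,\partial_j\Phi(g)-\Phi(\Gamma(f,g))\Bigr\Vert
\leq C\eps\norm f_{C^2}\norm g_{C^2}\;,\label{Phi1}\\
\Bigl|\ntr\Phi(f)(b)-\int f\,d\mu\Bigr|\leq C\eps\norm f_{C^1}\;,\label{Phi2}\\
\norm{\Phi(f)}\geq\norm f_\infty-C\eps\norm f_{C^1}\;.\label{Phi3}
\end{gather}
\emph{For each sufficiently small $\eps$, this construction works for every
$\delta$-cycle with $\delta$ small enough.}

\subsection{The classical limit}
\label{limit}
Carry out the construction with a sequence of accuracies $\eps^{(i)}\to0$.
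This gives densities $\mu_i$, bundles $E_i$, and homomorphisms $\Phi_i$. Fix
smooth functions $f_1,f_2,\dots$ which are dense in $C(M)$. Choose
$N_1<N_2<\cdots$ so that the following hold for the bundle $E_i$ whenever
$N\geq N_i$.
\begin{itemize}
\item $0<\dim\ker D\leq N^{m+1}$.
\item For $F=\Phi_i(f)$ and $F'=\Phi_i(g)$,  the error in \eqref{toeplitz} is
at most $(iN)^{-1}\norm f_{C^2}\norm g_{C^2}$.
\item For $F=\Phi_i(f_1),\dots,\Phi_i(f_i)$, both sequences in
\eqref{tlimits} are within $1/i$ of their limits.
\end{itemize}
Define
\begin{equation}
P_N:=T_N\circ\Phi_i\qquad(N_i\leq N<N_{i+1})\;,
\label{PN}
\end{equation}
and let $P_N$ be evaluation at a point for $N<N_1$.

These maps are unital and completely positive, and hence contractive.
Equations \eqref{toeplitz} and \eqref{Phi1} give \eqref{expansion}. That
implies \eqref{Q2}, and it implies \eqref{Q3} because
$\Gamma(f,g)-\Gamma(g,f)=-i\{f,g\}$. Condition \eqref{Q1} follows from
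\eqref{Phi3} for the $f_k$, and then for all $f$ by contractivity. Likewise,
\eqref{Phi2} shows that if the $\mu_i$ converge weakly, then their limit is
the limit trace.

To make $P_N$ surjective, choose positive matrices $Y_k$ which span $\A_N$
and add up to $1$, and distinct points $x^{(k)}\in M$. The map
$P'(f):=\sum f(x^{(k)})Y_k$ is unital, completely positive and surjective.
Hence $(1-s)P_N+sP'$ is surjective for all but finitely many $s$. Taking
$0<s\leq N^{-2}$ changes nothing else.

This shows that (c) implies (a), in the strong form stated. Section
\ref{obstruction} showed that (a) implies (b), and Appendix \ref{smoothing}
shows that (b) implies (c). Theorem \ref{thm1} is proved.
\gap

Now let $\pi$ be Poisson and recurrent, and let $\mu$ be an invariant
probability measure. By Section \ref{invariant}, all the $\pi_j\mu$ are
cycles. Appendix \ref{smoothing} then provides $\delta$-cycles, for every
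$\delta$, whose densities are as close to $\mu$ as we like in the weak
topology. So we can arrange that $\mu_i\to\mu$. If $\mu$ has full support,
recurrence need not be assumed, by the last remark of Section
\ref{recurrence}. The converse statements were proved in Section
\ref{invariant}. Theorem \ref{thm2} is proved.

\section{The Case of the Spheres}
\label{examples}
In this section, ``quantizable'' means having a subexponential quantization.

A Poisson structure on $S^2$ has the form $\pi=h\pi_{\mathrm{rd}}$, where
$\pi_{\mathrm{rd}}$ is dual to the round area form $\omega$. If $h\geq0$,
take $\kappa_1=(h+s)\pi_{\mathrm{rd}}$, and take $\mu$ proportional to
$\omega/(h+s)$. For small $s>0$ this is a $\delta$-cycle. The case $h\leq0$
is the same. If $h$ takes both signs, choose nonnegative bump functions
$\varphi_\pm$ with equal integrals, supported where $\pm h>0$. Then
$(\varphi_+-\varphi_-)\omega$ is a Lyapunov form. So \emph{$\pi$ is
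quantizable if and only if $h$ does not change sign}. The same holds on any
closed, connected, oriented surface.

When $h\geq0$ has a single, nondegenerate zero, the open leaf has infinite
area. The only invariant probability measure is then concentrated at the
zero. Recurrence is thus strictly weaker than the existence of an invariant
measure of full support.
\gap

Suppose that $f$ and $g$ are real functions on a Poisson manifold, with a
nonempty common zero set on which $\{f,g\}>0$. If $\varphi\geq0$ is a bump
function at the origin of $\R^2$ with small support, then
$\varphi(f,g)\,df\wedge dg$ is a Lyapunov form. For the standard Poisson--Lie
structure on $S^3=\mathrm{SU}(2)\subset\co^2$ (see \cite{l-w}), the bracket
$\{\operatorname{Re}z_1,\operatorname{Im}z_1\}$ is a nonzero multiple of
$|z_2|^2$. This Poisson manifold is therefore not quantizable.

Let $M$ be oriented, of dimension $2k+1\geq3$, and let $\pi$ have rank $2k$
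everywhere. For a $\delta$-cycle with $\delta$ small, $\kappa_k\inner\mu$ is
a closed 1-form with no zeros. So if $\pi$ is quantizable, then
$H^1(M;\R)\neq0$. In particular, no symplectic foliation of codimension one
on an odd sphere is quantizable.

On the other hand, if $V$ and $V'$ are commuting, volume preserving vector
fields on any sphere, then $V\wedge V'$ is unimodular and hence quantizable.
This includes the classical limits of the spheres of Connes and Landi
\cite{c-l}.
\gap

The existence theorem is most informative when there are no compact leaves to
quantize. Let $\Sigma$ be a closed symplectic manifold, and let its
fundamental group act on a closed manifold $Y$, preserving a smooth volume.
The quotient of $\widetilde\Sigma\times Y$ by this group is a unimodular
Poisson manifold, whose leaves are coverings of $\Sigma$. It is quantizable
whatever the group and the action may be. Every finitely presented group
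occurs here \cite{gom}, and no amenability or residual finiteness is
required.

\section{Final remarks}
\label{final}
Matrix quantizations of prequantizable closed symplectic manifolds were
constructed by Bordemann, Meinrenken and Schlichenmaier \cite{b-m-s} in the
K\"ahler case, and by Borthwick and Uribe \cite{b-u} in general. Hawkins
extended the quantization of vector bundles beyond coadjoint orbits in
\cite{haw2}. Toeplitz operators with endomorphism-valued symbols are treated
in \cite{m-m}, and the first order term of their product in \cite{ioo}.
Nothing in Section \ref{torus} is new. The axioms of Section \ref{quant},
together with a condition on the trace, are essentially those of matrix
regularization \cite{a-h-h}. The metric $G$ corresponds to the unsharpness
metric of \cite{i-k-p2}.

For degenerate brackets, Rieffel \cite{rie} quantized the Poisson structures
that come from actions of $\R^d$. Li \cite{li} constructed strict
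quantizations for arbitrary bivector fields, without the Jacobi identity.
Those algebras are generally infinite-dimensional, and Section
\ref{invariant} shows one way in which finite dimensions are more
restrictive. Matrix constructions for degenerate brackets have generally used
compact leaves or a group action; see \cite{sak} for varieties defined by
Casimir polynomials. I know of no earlier general criterion.
\gap

The model for Theorem \ref{thm1} is Pimsner's theorem \cite{pim} that the
crossed product by a homeomorphism is quasidiagonal precisely when the
homeomorphism is chain recurrent. The duality between cycles and exact
positive forms is Sullivan's \cite{sul}. The cycles $\pi_j\mu$ of a
unimodular Poisson manifold were used by Frejlich and M\u{a}rcu\c{t}
\cite{f-m} to study Poisson transversals. Using a superconnection to attach
currents to almost commuting matrices is familiar from the theory of D-branes
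\cite{a-s-t}.

Realizing a distribution of tangent planes by a weighted polyhedral cycle is
an idea of Burago and Ivanov \cite{b-i}; see also \cite{d-l-y}. In those
works a small proportion of the faces may have the wrong direction. An
estimate in operator norm allows no exceptions, and this is the reason for
Sections \ref{signed} and \ref{positive}. The description of a homomorphism
into matrices by points labeled with subspaces is Segal's model of connective
$K$-homology \cite{seg}. Appendix \ref{bundles} is a concrete form of the
fact that this theory splits rationally.
\gap

Two questions remain open. I do not know whether a nonrecurrent manifold can
have a quantization that fails to be subexponential. Also, the construction
gives no rate for $\eps_N$ in \eqref{expansion}. Requiring an error of order
$\hbar^2$ in the commutator, as in \cite{i-k-p1}, is a stronger condition,
and I make no claim about it.
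\gap

In summary, a closed Poisson manifold has a subexponential matrix
quantization exactly when it has no Lyapunov form. The quantization can then
be taken to be
$$
P_N=T_N\circ\Phi\;,
$$
where $T_N$ is the quantization of a vector bundle over a flat torus, and
$\Phi$ represents the functions on $M$ by commuting endomorphisms of that
bundle. The bundle changes slowly with $N$.

\begin{appendix}
\section{Smoothing}
\label{smoothing}
Consider tuples of currents $(\mu,\kappa_1\mu,\kappa_2\mu,\dots)$, of degrees
$0,2,4,\ldots$ up to $d$. Let $\K_\delta$ be the convex cone of those for
which $\mu$ is a finite nonnegative measure and $|\kappa_j-\pi_j|\leq\delta$.
Let $\K^\circ_\delta$ consist of those for which $\mu$ is a smooth, positive
density, the $\kappa_j$ are smooth, and the inequalities are strict. This is
an open convex cone in the Fr\'echet space of smooth tuples. After
normalization, its cycles are the $\delta$-cycles. The smooth elements of
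$\K_{\delta/2}$ lie in its closure.

Choose finitely many vector fields $V_a$ that span $TM$ at every point. Let
$g_s$ be the time one flow of $\sum s_aV_a$, and define an operator on
currents by
$$
\mathcal R:=\int(g_s)_*\,\varphi(s)\,ds\;,
$$
where $\varphi$ is a smooth probability density supported near $s=0$. The map
$(s,x)\mapsto(g_s(x),x)$ is a submersion there, so $\mathcal R$ has a smooth
kernel. It takes cycles to cycles, and positive smooth densities to positive
smooth densities. If the support of $\varphi$ is small enough, each $g_s$ is
so close to the identity in $C^1$ that it takes $\K_{\delta/3}$ into
$\K_{\delta/2}$. By convexity, so does $\mathcal R$.

Suppose that there is no $\delta$-cycle. By the Hahn--Banach theorem, there
is a continuous linear functional on smooth tuples which vanishes on cycles
and is strictly positive on $\K^\circ_\delta$. Its composition with
$\mathcal R$ is given by smooth forms $\alpha_0,\alpha_1,\dots$, of degrees
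$0,2,\dots$. These annihilate all smooth cycles. Hence $\alpha_0=0$, and the
other $\alpha_j$ are exact by the Hodge decomposition.

The composed functional is nonnegative on $\K_{\delta/3}$. Evaluating it on
the elements concentrated at a point gives \eqref{lyap}, with $\delta/3$ in
place of $\delta$. If $\mu$ is smooth and positive, then $\mathcal R$ takes
$(\mu,\pi_1\mu,\dots)$ into $\K^\circ_\delta$, so the $\alpha_j$ are not all
zero. Thus \emph{if $\pi$ is not recurrent, it has a Lyapunov form}.

Finally, let $\pi$ be recurrent, and let $\mu$ be a probability measure for
which all the $\pi_j\mu$ are cycles. Take a convex combination of
$\mathcal R(\mu,\pi_1\mu,\dots)$ with any $\delta$-cycle, giving the latter a
small positive weight. The result is a $\delta$-cycle. Its density tends
weakly to $\mu$ as that weight and the support of $\varphi$ shrink.

\section{Bundles with Prescribed Multiplicities}
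\label{bundles}
Let $p$ be a consistent family of rational probability distributions. I
construct here the bundle used in Section \ref{map}.

I use the following consequence of Bott periodicity (see \cite{hus}). Let
$1\leq k\leq n$, and consider complex vector bundles of a fixed rank greater
than $n$ over $S^k$. For odd $k$ they are all trivial. For $k=2j$, the
integral of the Chern character $\ch_j$ is a bijection from their isomorphism
classes to $\mathbb Z$.

The cells dual to the triangulation are
$$
D_v:=\{t_v=\max_wt_w\}\;,\qquad D_\sigma:=\bigcap_{v\in\sigma}D_v\;.
$$
Each $D_\sigma$ is a piecewise linear ball of dimension $n-\dim\sigma$. Its
boundary is the union of the $D_\rho$ with $\rho\supsetneq\sigma$. Orient all
of these cells, and let $\T^k$ be the union of those of dimension at most
$k$.

A \emph{system over $\T^k$} consists of a Hermitian bundle $E$ with a unitary
connection, defined near $\T^k$, and parallel orthogonal decompositions
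$1=\sum_\lambda Q_{v,\lambda}$, defined near $D_v\cap\T^k$. Near each
$D_\sigma\cap\T^k$, the projections for $v\in\sigma$ must commute and satisfy
\eqref{realize}. (In this appendix ``near'' means on a neighborhood in $\T$,
and neighborhoods are shrunk as needed.) Write $E_{\sigma,\lambda}$ for the
range of $Q_{\sigma,\lambda}$, with its induced connection.

The set $\T^0$ is finite. There is a system over it in which the nonzero
$E_{\sigma,\lambda}$ all have rank greater than $n$; take the rank of $E$ to
be a large common denominator of the weights.

Suppose that we have a system over $\T^k$, with $k<n$. Let $D_\sigma$ be a
cell of dimension $k+1$. The bundles $E_{\sigma,\lambda}$ are defined near
the sphere $\partial D_\sigma$. If they are trivial on it, extend each of
them, with its connection, to a neighborhood of $D_\sigma$. Extend $E$ as
their direct sum, and the $Q_{v,\lambda}$ as the projections onto the
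appropriate partial sums. The open cells are disjoint, and the interior of
$D_\sigma$ meets $D_v$ only for $v\in\sigma$. So if this can be done for
every such cell, it gives a system over $\T^{k+1}$.

There is no obstruction when $k$ is zero or odd. For $k=2j\geq2$, the
obstructions are the integers
$$
o(\sigma,\lambda):=\int_{\partial D_\sigma}\ch_j(E_{\sigma,\lambda})\;.
$$
Near a boundary face $D_\rho$, the bundle $E_{\sigma,\lambda}$ is the direct
sum of the $E_{\rho,\lambda'}$ with $\lambda'|_\sigma=\lambda$. This is a
direct sum of bundles with connection, so the Chern--Weil forms add exactly.
Therefore
\begin{equation}
o(\sigma,\lambda)=\sum_{\rho,\lambda'}[D_\sigma:D_\rho]\;\zeta(\rho,\lambda')\;,
\qquad\zeta(\rho,\lambda'):=\int_{D_\rho}\ch_j(E_{\rho,\lambda'})\;.
\label{obs}
\end{equation}
Here $[D_\sigma:D_\rho]$ is the incidence number, and the sum is over those
extensions $\lambda'$ of $\lambda$ with $p_\rho(\lambda')>0$.

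Regard \eqref{obs} as a finite system of linear equations with integer
coefficients. It has the real solution $\zeta$, so it has a rational one.
After replacing our system of bundles by a direct sum of copies of itself, we
may assume that there is an integer solution $\zeta'$.

In the interior of each $k$-cell $D_\rho$, choose a small, flat $k$-ball. On
a product neighborhood of the ball, reglue each nonzero $E_{\rho,\lambda'}$
using an element of $\pi_{2j-1}$ of the unitary group. Keep the bundle and
its connection unchanged near the boundary of the ball. This changes
$\zeta(\rho,\lambda')$ by any desired integer, which we take to be
$-\zeta'(\rho,\lambda')$. The direct sum of the new bundles is again a system
over $\T^k$, and by \eqref{obs} all of its obstructions vanish.

By induction there is a system over $\T$. Its projections are defined on open
sets $O_v\supset D_v$. We may shrink these so that the commutation and rank
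conditions hold on all of $\bigcap_{v\in\sigma}O_v$, for every simplex
$\sigma$.

It remains to replace the $O_v$, which may be very thin, by the $S_v$. Put
$t_*=1/(2n+2)$, and define a continuous map $g_0:\T\to\T$ in barycentric
coordinates by
$$
t_v\mapsto\frac{\min(t_v,t_*)}{\sum_w\min(t_w,t_*)}\;.
$$
It takes the closure of $S_v$ into $D_v$. A sufficiently close smooth
approximation $g$ therefore takes $S_v$ into $O_v$. The pullbacks by $g$ of
the bundle, the connection and the projections have all the properties
required in Section \ref{map}.
\end{appendix}

\section*{Notation}
\noindent
\begin{tabular}{rl}
$\pi_j$ & $\pi^{\wedge j}/j!$. Sec.~\ref{quant}.\\
$\varrho$ & Retraction of a tubular neighborhood onto $M$. Sec.~\ref{quant}.\\
$P_N$ & The quantization maps. Sec.~\ref{quant}, \eqref{PN}.\\
$\Gamma$ & First order term of the product. \eqref{Gamma}.\\
$(\mu,\kappa)$ & A $\delta$-cycle. Sec.~\ref{recurrence}.\\
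$\T$, $W$ & The flat torus and its universal cover. Sec.~\ref{torus}.\\
$T_N$ & Toeplitz map for a bundle over $\T$. Sec.~\ref{torus}.\\
$\F$, $\nu$ & $M\times\mathrm U(m)$ and its measure. Sec.~\ref{frames}.\\
$A(z)$ & The slope determined by $z\in\F$. Sec.~\ref{frames}.\\
$\I$ & Chain map from forms on $W\times\F$ to forms on $W$. Sec.~\ref{frames}.\\
$\La$ & The set of labels. Sec.~\ref{labels}.\\
$\phi_\lambda$, $\psi_\lambda$ & The fine and coarse partitions of unity. Sec.~\ref{labels}.\\
$\Lambda_v$ & The ideal label at the vertex $v$. Sec.~\ref{labels}.\\
$q_\sigma$, $p_\sigma$ & The signed and positive weights. Sec's \ref{signed}, \ref{positive}.\\
$Q_{\sigma,\lambda}$ & Projection belonging to a sheet. \eqref{realize}.\\
$\Phi$ & The many-valued map, as a homomorphism. \eqref{Phi}.\\
\end{tabular}

\end{document}
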